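\documentclass{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ls}{\lesssim}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}

\title{Sharp Continuum Limit for the Ablowitz--Ladik System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ablowitz--Ladik system converges to a decoupled pair of cubic nonlinear Schr\"odinger equations in $H^s(\R)$ for every $s>-\frac12$, with no filtering of the lattice data. For $s\leq-\frac12$, convergence fails generically. Below $L^2$, we also treat arbitrary carrier frequencies and weakly convergent data. At $s=-\frac12$, we show that the spin chain associated to the focusing system still converges.
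\end{abstract}

\maketitle

\section{Introduction}

The Ablowitz--Ladik system \cite{AL} is the lattice equation
\begin{equation}\label{AL}\tag{AL}
i\partial_t\alpha_n=-(\alpha_{n-1}-2\alpha_n+\alpha_{n+1})+\alpha_n\beta_n(\alpha_{n-1}+\alpha_{n+1}),\qquad \beta_n:=\pm\overline{\alpha_n}.
\end{equation}
Throughout, upper signs refer to the defocusing case and lower signs to the focusing case. The system is an integrable discretization of
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tq=-\partial_x^2q\pm2|q|^2q.
\end{equation}
The purpose of this paper is to determine the Sobolev spaces in which the first flow converges to the second as the mesh size $h$ tends to zero.

The dispersion relation $2-2\cos\theta$ has two critical points, and each gives rise to an envelope. Following Killip, Ouyang, Visan, and Wu \cite{KOVW}, we set
\begin{equation}\label{envelopes}
\begin{aligned}
\widehat{\psi^h}(t,\xi)&=\widehat\alpha(h^{-2}t,h\xi)\,1_{|h\xi|<\pi/2},\\
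\widehat{\phi^h}(t,\xi)&=e^{4ih^{-2}t}\,\widehat\alpha(h^{-2}t,\pi+h\xi)\,1_{|h\xi|<\pi/2}.
\end{aligned}
\end{equation}
Prescribing $\alpha(0)\in\ell^2$ is the same as prescribing $\psi^h(0)$ and $\phi^h(0)$. The main theorem of \cite{KOVW} concerns the data
\begin{equation}\label{filtered}
\psi^h(0)=P_{\leq N}\psi_0,\qquad \phi^h(0)=P_{\leq N}\phi_0,
\end{equation}
where $P_{\le N}$ is the sharp Fourier cutoff. It states that if $\psi_0,\phi_0\in L^2(\R)$ and $N=h^{-\gamma}$ with $0<\gamma\leq\frac{13}{18}$, then $(\psi^h,\phi^h)$ converges in $C([-T,T];L^2)$, for every $T>0$, to the solution of
\begin{equation}\label{system}
i\partial_t\psi=-\partial_x^2\psi\pm2|\psi|^2\psi,\qquad -i\partial_t\phi=-\partial_x^2\phi\pm2|\phi|^2\phi
\end{equation}
with data $(\psi_0,\phi_0)$.

Earlier work on lattice approximations of \eqref{NLS} assumed finite energy; see \cite{HY,KLS}. The $L^2$ theory has since been extended to the mKdV limit of \eqref{AL} in \cite{KOVW2} and to the non-integrable discrete NLS in \cite{Ouyang}. Recently, Koch and Liu \cite{KL} obtained the KdV limit of the FPU chain for $s>-\frac34$, and asked whether integrability allows one to reach the well-posedness threshold of the limiting equation. We know of no lattice limit for \eqref{NLS} below $L^2$, where the solution map ceases to be uniformly continuous.

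The threshold for \eqref{NLS} was found by Harrop-Griffiths, Killip, and Visan \cite[Theorem~1.1]{HKV}: for each $s>-\frac12$, the solution map extends uniquely from Schwartz space to a jointly continuous map $\R\times H^s\to H^s$. By solutions of \eqref{NLS} and \eqref{system} we mean those given by this map. Our main result is that the lattice converges in this entire range.

\begin{theorem}\label{T:main}
Fix $s>-\frac12$. Let $\alpha^h$ be solutions of \eqref{AL} with $\ell^2$ initial data such that $\psi^h(0)\to\psi_0$ and $\phi^h(0)\to\phi_0$ in $H^s(\R)$ as $h\to0$. Then $\alpha^h$ is global for small $h$, and
\[
\psi^h\to\psi\qtq{and}\phi^h\to\phi\qtq{in}C([-T,T];H^s(\R))
\]
for every $T>0$, where $(\psi,\phi)$ solves \eqref{system} with data $(\psi_0,\phi_0)$.
\end{theorem}

The hypothesis is just the conclusion at $t=0$. In particular, \eqref{filtered} is allowed for any $N\to\infty$ with $N\leq\frac\pi{2h}$. The range of $s$ cannot be enlarged:

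\begin{theorem}\label{T:sharp}
Fix $s\leq-\frac12$ and a choice of $N=N(h)\leq\frac\pi{2h}$ with $N\to\infty$. Take the data \eqref{filtered} with $\phi_0=0$. For $\psi_0$ in a dense $G_\delta$ subset of $H^s(\R)$,
\[
\limsup_{h\to0}\sup_{0\leq t\leq T}\|\psi^h(t)\|_{H^s}=\infty\quad\text{for every }T>0.
\]
Here $t$ is restricted to the lifespan of the lattice solution.
\end{theorem}

We will deduce Theorem~\ref{T:main} from a statement in which the critical points of the dispersion relation play no special role. Given $\vt\in\R$, define the envelope at carrier frequency $\vt$, viewed in the frame moving with the group velocity, by
\[
\widehat{q^{h,\vt}}(t,\xi)=e^{2ih^{-2}t(1-\cos\vt+h\xi\sin\vt)}\,\widehat\alpha(h^{-2}t,\vt+h\xi)\,1_{|h\xi|<\pi}.
\]

\begin{theorem}\label{T:carrier}
Fix $-\frac12<s<0$ and $\vt\in\R$. Let $\alpha^h$ be solutions of \eqref{AL} such that $q^{h,\vt}(0)$ is bounded in $H^s$ and converges weakly to $q_0$. Let $q$ solve \eqref{NLS} with data $q_0$. Then
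\[
q^{h,\vt}(t)\rightharpoonup q(t\cos\vt)\quad\text{weakly in $H^s$, locally uniformly in $t$.}
\]
If $q^{h,\vt}(0)\to q_0$ in norm, then the convergence holds in $C([-T,T];H^s)$ for all $T$.
\end{theorem}

For example, consider $\alpha_n(0)=h\sum_le^{in\vt_l}[P_{\leq N}f_l](hn)$ with finitely many $f_l\in H^s$, where $N\to\infty$ and $2Nh$ is at most the least distance between the carriers on the circle. Then $q^{h,\vt_l}(0)\to f_l$ in $H^s$ for each $l$, so all the envelopes decouple. The inflection points $\vt=\frac\pi2,\frac{3\pi}2$ are permitted; there the envelope is stationary on this time scale.

At the critical regularity, part of Theorem~\ref{T:main} survives. The discrete Hasimoto transform \cite{AKV,Ishimori}, recalled in Section~\ref{S:6}, turns a solution of the focusing system into unit vectors $S_n(t)\in\R^3$, determined up to one rotation, which obey
\begin{equation}\label{chain}
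\partial_tS_n=-2S_n\times\Bigl(\frac{S_{n+1}}{1+S_n\cdot S_{n+1}}+\frac{S_{n-1}}{1+S_n\cdot S_{n-1}}\Bigr).
\end{equation}
Write $S^h(t,x)=S_{\lfloor x/h\rfloor}(h^{-2}t)$.

\begin{theorem}\label{T:spin}
In the focusing case, suppose $\psi^h(0)\to\psi_0$ and $\phi^h(0)\to\phi_0$ in $H^{-1/2}(\R)$. Then the rotations can be chosen so that $S^h$ converges in $C([-T,T];L^2_{loc}(\R))$ for every $T>0$. The limit takes values in the unit sphere and, up to a rotation, depends only on $\psi_0$.
\end{theorem}

We do not prove a defocusing analogue of Theorem~\ref{T:spin}, and our method gives no rates of convergence.

\subsection{Outline of the proof}
As in \cite{KOVW}, we combine compactness with uniqueness. Below $L^2$, however, the Duhamel formula can no longer be used to identify the limit. We identify it through the Lax pair instead.

Let $\Psi(\lambda)$ be the matrix that transports solutions of the Lax pair from the origin of spacetime to the point $(t,x)$. It is entire in the spectral parameter $\lambda$. For $\Re\lambda>0$, it factors into the Jost matrices at the two points and an explicit exponential. If two sequences of lattice solutions have the same limiting initial data, then the exponentials cancel in the quotient of their limiting transfer matrices. We show that this quotient is bounded, and so constant. The two limits then have the same Jost solutions at time $t$, and hence the same potential. It remains only to exhibit one sequence with the correct limit, which we take from \cite{KOVW}.

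Liouville's theorem is the traditional route to uniqueness in inverse scattering; compare Bennewitz's proof of the Borg--Marchenko theorem \cite{Bennewitz}. The entire solution of the Lax pair also underlies the robust inverse scattering transform of Bilman and Miller \cite{BM}. What makes the idea usable here is that subharmonicity bounds $\Psi$ across the spectrum, uniformly in $h$, using only estimates at large real $\lambda$. No local smoothing is needed.

Section~\ref{S:3} supplies these estimates, together with $H^s$ bounds. The latter come from the transmission coefficient, following the strategy of \cite{KVZ,KT}; see \cite{HKVlattice,KOVW} for its use with \eqref{AL}. The uniqueness argument is in Section~\ref{S:4}. Theorems~\ref{T:main} and~\ref{T:carrier} are proved in Section~\ref{S:5}, and Theorems~\ref{T:sharp} and~\ref{T:spin} in Section~\ref{S:6}.

\section{Preliminaries}

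Implicit constants may depend on $s$, but not on $h$ or $\kappa$. Matrices carry the operator norm, $\sigma_3=\diag(1,-1)$, and $\HH=\{\lambda:\Re\lambda>0\}$. We write $(\tau f)_n=f_{n+1}$. Our Fourier transforms are $\widehat f(\xi)=\int fe^{-ix\xi}\,dx$ and $\widehat\alpha(\theta)=\sum\alpha_ne^{-in\theta}$.

The substitution $\alpha_n(t)\mapsto e^{-in\vt+2i(1-\cos\vt)t}\alpha_n(t)$ converts \eqref{AL} into
\begin{equation}\label{ALv}
i\partial_t\alpha_n=2\cos\vt\,\alpha_n-(1-\alpha_n\beta_n)(\zeta\alpha_{n+1}+\bar\zeta\alpha_{n-1}),\qquad\zeta=e^{i\vt}.
\end{equation}
From now on, $\alpha$ denotes an $\ell^2$ solution of \eqref{ALv}, with $\|\alpha(0)\|_{\ell^\infty}<1$ in the defocusing case. Conservation of $\sum\log(1-\alpha_n\beta_n)$ makes such solutions global. We set
\[
u_n(t)=h^{-1}\alpha_n(h^{-2}t).
\]

We identify a sequence $f$ with the function on $\R$ that has Fourier support in $[-\frac\pi h,\frac\pi h]$ and takes the value $f_n$ at $nh$. Thus $\|f\|_{L^2}^2=h\sum|f_n|^2$ and
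\begin{equation}\label{frame}
q^{h,\vt}(t,x)=u(t,x+2h^{-1}t\sin\vt).
\end{equation}
Products of sequences are always formed on the lattice, before interpolating. For $\kappa>0$, let
\[
\|f\|_{r,\kappa}^2=\int(\kappa^2+\xi^2)^r|\widehat f(\xi)|^2\,\tfrac{d\xi}{2\pi}\qtq{and}\eps_\kappa(f)=\kappa^{-\frac12-s}\|f\|_{s,\kappa}.
\]
For $-\frac12<s\leq0$, the quantity $\eps_\kappa(f)$ decreases with $\kappa$, and
\begin{equation}\label{l2}
\|\alpha\|_{\ell^2}\ls(h\kappa)^{\frac12+s}\eps_\kappa(u)\quad\text{for }\kappa\leq h^{-1}.
\end{equation}

\begin{lemma}\label{L:product}
Fix $-\frac12<s\leq0$ and $|r|\leq1+s$. On the lattice and on the line,
\[
\|f\|_{L^\infty}\ls\kappa^{-\frac12-s}\|f\|_{1+s,\kappa}\qtq{and}\|fg\|_{r,\kappa}\ls\kappa^{-\frac12-s}\|f\|_{1+s,\kappa}\|g\|_{r,\kappa}.
\]
On the lattice, $\|1_{k<n}f_k\|_{-s,\kappa}\ls\|f\|_{-s,\kappa}$ uniformly in $n$.
\end{lemma}

\begin{proof}
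By Cauchy--Schwarz, $\|\widehat f\|_{L^1}\ls\kappa^{-1/2-s}\|f\|_{1+s,\kappa}$. Products correspond to convolutions on $\R$ or on $\R/2\pi h^{-1}\Z$. On either group, the distance to the origin is subadditive. Young's inequality therefore gives the case $r=1+s$, and duality and interpolation give the others. Multiplication by $1_{k<n}$ is a modulated Riesz projection on the Fourier side. It is bounded by \cite{HMW}, because the weights $(\delta^2+\theta^2)^{-s}$ satisfy the $A_2$ condition on the circle uniformly in $\delta$.
\end{proof}

The next lemma lets us bound an entire function using information at one point of $\HH$.

\begin{lemma}\label{L:subharmonic}
Let $F$ be an entire matrix-valued function with $\|F(-\bar\lambda)\|=\|F(\lambda)\|$, and let $b$ be holomorphic on $\HH$ with $|b|\leq1$. If $\|F\|\leq C/|b|$ on $D^+=\{\lambda\in\HH:|\lambda|<R\}$, then
\[
\sup_{|\lambda|\leq R/2}\|F(\lambda)\|\leq C|b(R)|^{-32}.
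\]
\end{lemma}

\begin{proof}
The map $\lambda\mapsto(\lambda-R)/(\lambda+R)$ sends $\HH$ onto the unit disk, and its derivative has modulus at least $1/(2R)$ on $D^+$. The submean inequality for $\log|b|\leq0$ on the disk thus gives
\[
\iint_{D^+}\log\tfrac1{|b|}\leq4\pi R^2\log\tfrac1{|b(R)|}.
\]
Now apply the submean inequality to $\log(\|F\|/C)$ on disks of radius $R/2$, using the symmetry to treat the left half-plane.
\end{proof}

\section{Conservation Laws}\label{S:3}

Let $z=e^{h\lambda}$, $w=z^{-2}$, $\rho_n=\sqrt{1-\alpha_n\beta_n}$, and
\[
\omega=\cosh(2h\lambda+i\vt)-\cos\vt,\qquad\omega_n=\omega-\Re(\zeta\alpha_n\beta_{n-1}).
\]
We use the Ablowitz--Ladik Lax pair in the form
\begin{gather*}
T_n=R_nz^{\sigma_3},\qquad R_n=\frac1{\rho_n}\begin{pmatrix}1&\alpha_n\\\beta_n&1\end{pmatrix},\\
W_n=i\begin{pmatrix}\omega_n&\zeta\alpha_n-\bar\zeta w\alpha_{n-1}\\\zeta w^{-1}\beta_{n-1}-\bar\zeta\beta_n&-\omega_n\end{pmatrix}.
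\end{gather*}
Multiplying out shows that \eqref{ALv} implies $\partial_tT_n=W_{n+1}T_n-T_nW_n$. Hence there is a unique \emph{transfer matrix} $\Psi_n(t;\lambda)$ with
\[
\Psi_{n+1}=T_n\Psi_n,\qquad\partial_t\Psi_n=W_n\Psi_n,\qquad\Psi_0(0)=I.
\]
It is entire in $\lambda$ and has determinant one. For imaginary $\lambda$, both equations preserve the form $J=\diag(1,\mp1)$. By analytic continuation,
\begin{equation}\label{symmetry}
\Psi(-\bar\lambda)^*J\Psi(\lambda)=J\quad\text{for all }\lambda\in\C.
\end{equation}
Any $SL_2(\C)$-valued function obeying \eqref{symmetry} satisfies $\|\Psi(-\bar\lambda)\|=\|\Psi(\lambda)\|$.

We first collect the properties of Jost solutions that hold without smallness. The recursion \eqref{Schur} below is the Schur algorithm, and \eqref{CD} is a Christoffel--Darboux identity; see \cite{Simon}.

\begin{lemma}\label{L:Jost}
For $\lambda\in\HH$, there are unique solutions of $v_{n+1}=z^{-1}T_nv_n$ and $\tilde v_{n+1}=zT_n\tilde v_n$ with $v_{-\infty}=(1,0)^T$ and $\tilde v_{+\infty}=(0,1)^T$. The matrix $X_n=[v_n\ \tilde v_n]$ is holomorphic in $\lambda$ and has the following properties.

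\textup{(a)} The determinant $a(\lambda)=\det X_n(t)$ is independent of $n$ and $t$, and
\begin{equation}\label{factor}
\Psi_n(t)X_0(0)=X_n(t)\,e^{(nh\lambda+i\omega t)\sigma_3}.
\end{equation}

\textup{(b)} Let $b_n=a$ in the focusing case and $b_n=(v_n^1\tilde v_n^2)^{-1}$ in the defocusing case. Then $b_n$ is holomorphic on $\HH$, $|b_n|\leq1$, and $\|X_n\|,\|X_n^{-1}\|\leq2/|b_n|$.

\textup{(c)} If $v$ is bounded, as it always is in the focusing case, then $v_{+\infty}=(a,0)^T$.
\end{lemma}

\begin{proof}
The recursion for $v$ reads $v_{n+1}=R_n\diag(1,w)v_n$. It is solved by
\begin{equation}\label{product}
v_n^1=\prod_{k<n}\rho_k^{-1}(1+w\alpha_km_k),\qquad v_n^2=m_nv_n^1,
\end{equation}
whenever $m\in\ell^2$ satisfies
\begin{equation}\label{Schur}
(\tau-w)m=\beta-w\,\alpha\,m\,\tau m.
\end{equation}
Since $|w|<1$, the operator $\tau-w$ is invertible on $\ell^2$. If we truncate $\alpha$ to a sufficiently remote left half-line, then \eqref{Schur} is solved by contraction mapping, holomorphically and locally uniformly in $\lambda$. This constructs $v$ on that half-line, and the recursion extends it to $\Z$. The Wronskian of two solutions is multiplied by $w$ at each step, so it vanishes if both are bounded at $-\infty$. This proves uniqueness. The second column is obtained by reflection:
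\begin{equation}\label{reflect}
\tilde v_n=(wv^{\flat,2}_{-n},\,v^{\flat,1}_{-n})^T,\quad\text{where $v^\flat$ is built from }\alpha_n^\flat=-\beta_{-n-1}.
\end{equation}

For (a), note that $T_nX_n=X_{n+1}z^{\sigma_3}$. The matrix $\Theta_n(t)=\Psi_n(t)\Psi_n(0)^{-1}$ solves $\partial_t\Theta_n=W_n\Theta_n$, so it tends to $e^{i\omega t\sigma_3}$ as $|n|\to\infty$. Thus the columns of $\Theta_n(t)X_n(0)e^{-i\omega t\sigma_3}$ satisfy the recursions and boundary conditions at time $t$. By uniqueness, this matrix is $X_n(t)$. This gives \eqref{factor}, and taking determinants completes (a).

As $R_n$ preserves $J$,
\begin{equation}\label{CD}
|v_{n+1}^1|^2\mp|v_{n+1}^2|^2=|v_n^1|^2\mp|w|^2|v_n^2|^2.
\end{equation}
In the focusing case, it follows from this and \eqref{reflect} that $|v_n|,|\tilde v_n|\leq1$, and so $|a|\leq1$. In the defocusing case, we get $|v_n^1|^2-|v_n^2|^2\geq1$ and $|\tilde v_n^2|^2-|\tilde v_n^1|^2\geq1$. These imply $|a|\geq1$ and $\|X_n\|\leq2|v_n^1\tilde v_n^2|$. Since $\|X_n^{-1}\|=\|X_n\|/|a|$, we obtain (b).

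If $v$ is bounded, then summing \eqref{CD} shows that $v^2\in\ell^2$. Letting $n\to+\infty$ in $a=\det X_n$ gives (c).
\end{proof}

We need quantitative estimates only for real $\lambda=\kappa$. In this case we write
\[
\A(\kappa)=\pm\log|a(\kappa)|^2\qtq{and}\A^{[2]}(\kappa)=\int_{-\pi}^\pi\frac{1-w^2}{|e^{i\theta}-w|^2}|\widehat\alpha(\theta)|^2\,\frac{d\theta}{2\pi}.
\]
By Lemma~\ref{L:Jost}, $\A(\kappa)$ is conserved. For $\kappa\leq h^{-1}$ and $|h\xi|\leq\pi$, the symbol of $D=h^{-1}(\tau-w)$ has modulus comparable to $(\kappa^2+\xi^2)^{1/2}$. In particular, $\A^{[2]}(\kappa)\simeq\kappa\|u\|_{-1,\kappa}^2$.

\begin{lemma}\label{L:Riccati}
Fix $-\frac12<s\leq0$. There is $\eps_*>0$ so that if $\lambda=\kappa\leq h^{-1}$ and $\eps:=\eps_\kappa(u)\leq\eps_*$, then $m=v^2/v^1$ satisfies
\begin{gather}
\|m\|_{1+s,\kappa}\ls\|u\|_{s,\kappa},\qquad\sup_n\|X_n-I\|\ls\eps,\label{small}\\
\A(\kappa)=\sum_n\int_{w^2}^1\frac{|m_n|^2\,dr}{1\mp r|m_n|^2},\qquad\Bigl|\sqrt{\A(\kappa)}-\sqrt{\A^{[2]}(\kappa)}\Bigr|\ls\eps^3.\label{density}
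\end{gather}
If $u_*$ also obeys this smallness condition, then
\begin{equation}\label{biLip}
\|m-m_*\|_{1+s,\kappa}\simeq\|u-u_*\|_{s,\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{Schur} can be written as
\begin{equation}\label{Riccati}
Dm=\pm\bar u-w\,u\,m\,\tau m.
\end{equation}
By Lemma~\ref{L:product},
\begin{equation}\label{trilinear}
\|ufg\|_{s,\kappa}\ls\kappa^{-1-2s}\|u\|_{s,\kappa}\|f\|_{1+s,\kappa}\|g\|_{1+s,\kappa}.
\end{equation}
So \eqref{Riccati} can be solved by contraction mapping in a ball $\|m\|_{1+s,\kappa}\leq C\|u\|_{s,\kappa}$, and the solution obeys
\begin{equation}\label{remainder}
\|m\|_{L^\infty}\ls\eps,\qquad\kappa^{\frac12}\|m\mp D^{-1}\bar u\|_{L^2}\leq\kappa^{-\frac12-s}\|m\mp D^{-1}\bar u\|_{1+s,\kappa}\ls\eps^3.
\end{equation}
Via \eqref{product}, this solution produces the Jost solution. Subtracting the equations for $m$ and $m_*$ and using \eqref{trilinear} gives both inequalities in \eqref{biLip}.

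Next, \eqref{l2} and \eqref{product} give $\log v_n^1=w\sum_{k<n}\alpha_km_k+O(\eps^2)$. By Lemma~\ref{L:product},
\[
\Bigl|\sum_{k<n}\alpha_km_k\Bigr|\leq\|u\|_{s,\kappa}\|1_{k<n}m_k\|_{-s,\kappa}\ls\kappa^{-1-2s}\|u\|_{s,\kappa}\|m\|_{1+s,\kappa}\ls\eps^2.
\]
Together with \eqref{reflect}, this proves \eqref{small}.

By \eqref{CD}, the quantity $|v_n^1|^2\mp|v_n^2|^2$ is multiplied at each step by the factor $(1\mp w^2|m_n|^2)/(1\mp|m_n|^2)$. Its limits at the two ends of the lattice are $1$ and $|a|^2$. This gives the formula in \eqref{density}, and hence
\[
\A(\kappa)=(1+O(\eps^2))\tfrac{1-w^2}h\|m\|_{L^2}^2,\qtq{while}\A^{[2]}(\kappa)=\tfrac{1-w^2}h\|D^{-1}\bar u\|_{L^2}^2\ls\eps^2.
\]
The estimate in \eqref{density} now follows from \eqref{remainder}.
\end{proof}

\begin{proposition}\label{P:apriori}
Fix $-\frac12<s<0$. If $K\leq\frac1{2h}$ and $\eps_K(u(0))$ is sufficiently small, depending only on $s$, then $\|u(t)\|_{s,K}\ls\|u(0)\|_{s,K}$ uniformly for $t\in\R$.
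\end{proposition}

\begin{proof}
For $|h\xi|\leq\pi$, we have $\int_K^{1/h}\kappa^{2s+1}(\kappa^2+\xi^2)^{-1}\,d\kappa\simeq(K^2+\xi^2)^s$. Therefore
\[
\|u\|_{s,K}^2\simeq\int_K^{1/h}\kappa^{2s}\A^{[2]}(\kappa)\,d\kappa.
\]
Moreover,
\[
\int_K^\infty\kappa^{2s}\eps_\kappa(u)^6\,d\kappa\leq\eps_K(u)^4\|u\|_{s,K}^2\int_K^\infty\bigl(\tfrac K\kappa\bigr)^{2+4s}\,\tfrac{d\kappa}\kappa\ls\eps_K(u)^4\|u\|_{s,K}^2.
\]
By \eqref{density}, as long as $\eps_K(u(t))$ is small, $\|u(t)\|_{s,K}^2$ is comparable to the conserved quantity $\int_K^{1/h}\kappa^{2s}\A(\kappa)\,d\kappa$. A continuity argument finishes the proof.
\end{proof}

We close this section by sending $h\to0$ in \eqref{Riccati}. Part (b) will take the place of a tightness argument.

\begin{lemma}\label{L:limit}
Fix $-\frac12<s<0$ and let $s'=\frac s2-\frac14$. Let $h_j\to0$, and let $u_j$ be sequences on $h_j\Z$ with $\|u_j\|_{H^s}\leq B$ and $u_j\rightharpoonup q$. The following hold for $\kappa\geq\kappa_0(B,s)$.

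\textup{(a)} The functions $m_j$ converge locally uniformly to a function $m[q]$, which depends only on $q$ and $\kappa$. The map $q\mapsto m[q]$ is injective. The ratio $\tilde v_0^1/\tilde v_0^2$ also converges to a limit depending only on $q$ and $\kappa$.

\textup{(b)} Let $\A[q]=4\kappa\int|m[q]|^2(1\mp|m[q]|^2)^{-1}\,dx$. If $u_j\to q$ in $H^s$, then $\A_j(\kappa)\to\A[q]$. Conversely, if $\A_j(\kappa)\to\A[q]$, then $u_j\to q$ in $H^{s'}$.
\end{lemma}

\begin{proof}
Choose $\kappa_0$ so that Lemma~\ref{L:Riccati} applies, with both exponents $s$ and $s'$, to all potentials of $H^s$ norm at most $2B$ once $h\leq1/\kappa$. By \eqref{small}, a subsequence of $m_j$ converges to some $m$ weakly in $H^{1+s}$ and locally uniformly. Then $\tau m_j\to m$ locally uniformly as well. We claim that
\begin{equation}\label{contRiccati}
m'+2\kappa m=\pm\bar q-qm^2.
\end{equation}
Test \eqref{Riccati} against $\varphi$ with $\widehat\varphi\in C_c^\infty$. The linear terms converge by Plancherel. In the cubic term, the contribution of $P_{>N}u_j$ is at most
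\[
\|P_{>N}u_j\|_{H^{-1-s}}\|\varphi\,m_j\,\tau m_j\|_{H^{1+s}}\ls_{\varphi,\kappa,B}N^{-1-2s},
\]
and the same bound holds on the line. The functions $P_{\leq N}u_j$ are uniformly bounded and converge locally uniformly to $P_{\leq N}q$, so their contribution is a convergent Riemann sum. Sending $N\to\infty$ proves \eqref{contRiccati}.

The pair $(q,m)$ inherits the smallness of $(u_j,m_j)$. By \eqref{trilinear} on the line, \eqref{biLip} holds for any two such solutions of \eqref{contRiccati}. Thus $m$ and $q$ determine one another, and the whole sequence $m_j$ converges. The claim about $\tilde v$ follows from \eqref{reflect}.

For (b), the summands in \eqref{density} are comparable to $\kappa h_j|m_{j,n}|^2$. In view of (a), we have $\A_j(\kappa)\to\A[q]$ if and only if
\begin{equation}\label{tight}
\lim_{L\to\infty}\limsup_{j\to\infty}\,h_j\sum_{|nh_j|>L}|m_{j,n}|^2=0.
\end{equation}
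If $u_j$ consists of samples of a fixed function in $C_c^\infty$, then $m_j$ vanishes to the left of its support and decays like $e^{-2\kappa nh_j}$ to the right. So \eqref{tight} holds in this case. By \eqref{biLip} and density, it holds whenever $u_j\to q$ in $H^s$.

Conversely, assume \eqref{tight} and compare $u_j$ with $u_j^*=P_{\leq\pi/h_j}q$. Both $m_j$ and $m_j^*$ satisfy \eqref{tight} and have the same local limit, so $\|m_j-m_j^*\|_{L^2}\to0$. By interpolation, the same is true in $H^{1+s'}$. Now \eqref{biLip} with exponent $s'$ gives $\|u_j-u_j^*\|_{H^{s'}}\to0$.
\end{proof}

\section{Rigidity of Transfer Matrices}\label{S:4}

Consider $h_j\to0$, solutions $\alpha^j$ of \eqref{ALv}, times $t_j\to t$, and integers $n_j$ with
\begin{equation}\label{location}
h_jn_j-2h_j^{-1}t_j\sin\vt\to x.
\end{equation}
To these we associate
\[
\Psi^j=\Psi_{n_j}(h_j^{-2}t_j),\quad X^j=X_{n_j}(h_j^{-2}t_j),\quad Y^j=X_0(0),\quad b^j=b_{n_j}(h_j^{-2}t_j)\,b_0(0).
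\]
We call the sequence \emph{admissible} if $\liminf_j|b^j(\kappa)|\geq\frac12$ for all large real $\kappa$.

\begin{proposition}\label{P:rigid}
Every admissible sequence has a subsequence along which $\Psi^j\to\Psi$ locally uniformly on $\C$, while $X^j(\kappa)\to X(\kappa)$ and $Y^j(\kappa)\to Y(\kappa)$ for all large $\kappa$, with invertible limits.

Let $\Psi_*,X_*,Y_*$ arise in this way from a second admissible sequence, with the same values of $x$ and of $t\cos\vt$. If $Y(\kappa)^{-1}Y_*(\kappa)$ is diagonal for all large $\kappa$, then $E=\Psi\Psi_*^{-1}$ is independent of $\lambda$, and
\begin{equation}\label{E}
E=X(\kappa)Y(\kappa)^{-1}Y_*(\kappa)X_*(\kappa)^{-1}\quad\text{for all large }\kappa.
\end{equation}

In the focusing case, all this remains true if $\Psi^j,X^j,Y^j$ are replaced by $U_j\Psi^jV_j^{-1}$, $U_jX^j$, $V_jY^j$ with constant matrices $U_j,V_j\in SU(2)$.
\end{proposition}

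\begin{proof}
By \eqref{factor}, $\Psi^j=X^je^{\Lambda_j\sigma_3}(Y^j)^{-1}$ on $\HH$, away from the zeros of $b^j$. Here
\[
\Lambda_j=n_jh_j\lambda+ih_j^{-2}t_j\bigl[\cos\vt\,(\cosh2h_j\lambda-1)+i\sin\vt\sinh2h_j\lambda\bigr].
\]
By \eqref{location}, $\Lambda_j\to\Lambda=x\lambda+2it\lambda^2\cos\vt$ locally uniformly. Lemma~\ref{L:Jost} gives $\|\Psi^j\|\leq4e^{|\Lambda_j|}/|b^j|$ on $\HH$. By \eqref{symmetry}, Lemma~\ref{L:subharmonic}, and admissibility, $\Psi^j$ is bounded on every compact subset of $\C$.

The function $b^j$ is bounded and holomorphic on $\HH$, and so are its products with $X^j$, $Y^j$, and their inverses. By Montel's theorem, all of these converge along a subsequence, as does $\Psi^j$. The limit $b$ satisfies $|b(\kappa)|\geq\frac12$ for large $\kappa$. Away from the discrete zero set of $b$, we obtain invertible holomorphic limits $X$ and $Y$ with
\[
\Psi=Xe^{\Lambda\sigma_3}Y^{-1},\qquad\|X\|\|Y^{-1}\|\leq4/|b|,\qquad\|X^{-1}\|\|Y\|\leq4/|b|.
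\]

Now consider two sequences. They have the same $\Lambda$. By the identity theorem, $Y^{-1}Y_*$ is diagonal throughout $\HH$, off the zeros of $bb_*$. It therefore commutes with $e^{\Lambda\sigma_3}$, and
\[
E=XY^{-1}Y_*X_*^{-1},\qtq{whence}\|E\|\leq16/|bb_*|\quad\text{on }\HH.
\]
But $E$ is entire, has determinant one, and satisfies \eqref{symmetry}. Lemma~\ref{L:subharmonic} yields $\|E\|\leq16\cdot4^{32}$ on $|\lambda|\leq R/2$ for all large $R$. By Liouville's theorem, $E$ is constant.

In the focusing case $J=I$, so the unitary factors preserve every property that we have used.
\end{proof}

\section{Convergence of the flows}\label{S:5}

\begin{proof}[Proof of Theorem~\ref{T:carrier}]
By \eqref{l2} and Proposition~\ref{P:apriori}, for small $h$ the solutions are global and bounded in $H^s$, uniformly in $t$ and $h$. As $q$ is continuous in time, it suffices to prove that $q^{h_j,\vt}(t_j)$ converges to $q(t\cos\vt)$, weakly or strongly as appropriate, whenever $h_j\to0$ and $t_j\to t$.

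\emph{A comparison sequence.} Choose Schwartz functions converging to $q_0$ in $H^s$, and apply the theorem of \cite{KOVW} to each of them with $\phi_0=0$. By a diagonal argument and the continuity of the \eqref{NLS} flow, we obtain $h_j^*\to0$ and solutions with carrier $0$ such that
\begin{equation}\label{reference}
u_*^j(t')\to q(t')\quad\text{in $H^s$ for every }t'\in\R.
\end{equation}

\emph{Weak convergence.} Passing to a subsequence, suppose $q^{h_j,\vt}(t_j)\rightharpoonup f$. By \eqref{frame}, the shift of $u^j(t_j)$ by $k_j=\lfloor2h_j^{-2}t_j\sin\vt\rfloor$ sites differs from $q^{h_j,\vt}(t_j)$ by a translation of length less than $h_j$. So it also converges weakly to $f$.

Fix $x\in\R$. We apply Proposition~\ref{P:rigid} to our sequence, with $n_j=k_j+\lfloor x/h_j\rfloor$, and to the comparison sequence, at time $t\cos\vt$ and site $\lfloor x/h_j^*\rfloor$. By \eqref{small}, both are admissible, and
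\begin{equation}\label{near I}
X,\ Y,\ X_*,\ Y_*=I+O(\kappa^{-\frac12-s})\quad\text{as }\kappa\to\infty.
\end{equation}
The threshold for $\kappa$ here depends only on the $H^s$ bounds.

Both sequences have initial data converging weakly to $q_0$. By Lemma~\ref{L:limit}(a), the corresponding columns of $Y$ and $Y_*$ are parallel, so $Y^{-1}Y_*$ is diagonal. Sending $\kappa\to\infty$ in \eqref{E} and using \eqref{near I}, we find $E=I$. Hence $X_*=XY^{-1}Y_*$, and the first columns of $X$ and $X_*$ are parallel. By Lemma~\ref{L:limit}(a), this says that
\[
m[f](x)=m[q(t\cos\vt)](x).
\]
As $x$ was arbitrary, injectivity gives $f=q(t\cos\vt)$.

\emph{Strong convergence.} Suppose the data converge in norm, and fix a large $\kappa$. Applying Lemma~\ref{L:limit}(b) to \eqref{reference} and using the conservation of $\A(\kappa)$, we see that $\A[q(t\cos\vt)]=\A[q_0]$. For our own sequence, the conserved quantity $\A_j(\kappa)$ converges to $\A[q_0]$. The converse part of Lemma~\ref{L:limit}(b) now shows that $q^{h_j,\vt}(t_j)\to q(t\cos\vt)$ in $H^{s'}$. Finally, Proposition~\ref{P:apriori} gives
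\[
\limsup_{j\to\infty}\|P_{>K}u^j(t_j)\|_{H^s}\ls\|q_0\|_{s,K}\to0\quad\text{as }K\to\infty,
\]
which upgrades the convergence to $H^s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\emph{The case $s<0$.} The functions $\psi^h$ and $\phi^h$ are the restrictions of $q^{h,0}$ and $q^{h,\pi}$ to frequencies $|h\xi|<\frac\pi2$. Moreover,
\begin{equation}\label{other}
\|q^{h,0}(0)-\psi^h(0)\|_{H^s}\ls\|\phi^h(0)\|_{s,1/h}\to0
\end{equation}
by dominated convergence. Likewise, $q^{h,\pi}(0)-\phi^h(0)\to0$. The result follows from Theorem~\ref{T:carrier} with $\vt=0$ and $\vt=\pi$.

\emph{The case $s=0$.} We already have convergence in $C([-T,T];H^{-1/4})$. Conservation of $\sum\log(1-\alpha_n\beta_n)$ shows that
\begin{equation}\label{mass}
\|\psi^h(t)\|_{L^2}^2+\|\phi^h(t)\|_{L^2}^2=\|u(t)\|_{L^2}^2=\|u(0)\|_{L^2}^2+O(h).
\end{equation}
This converges to $\|\psi_0\|_{L^2}^2+\|\phi_0\|_{L^2}^2$, which is conserved by \eqref{system}. Thus along any $h_j\to0$ and $t_j\to t$, the pair converges weakly in $L^2\times L^2$ and its norm converges to that of the limit. So it converges strongly.

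\emph{The case $s>0$.} Take $\vt=0$, let $d(\xi)=\dist(\xi,\pi h^{-1}\Z)$, and define
\[
e_N(t)^2=\|P_{>N}\psi^h(t)\|_{L^2}^2+\|P_{>N}\phi^h(t)\|_{L^2}^2=\int_{d(\xi)>N}|\widehat u(t,\xi)|^2\,\tfrac{d\xi}{2\pi}.
\]
Given the convergence in $L^2$, it suffices to show that
\begin{equation}\label{equi}
\lim_{K\to\infty}\limsup_{h\to0}\sup_{|t|\leq T}\sum_{N\geq K}N^{2s}e_N(t)^2=0,
\end{equation}
where sums are over dyadic $N$. Constants may now depend on the data and on $T$.

We begin with the conservation law used in \cite[Proposition~3.3]{KOVW}. Let $\A_0^{[2]}$ and $\A_\pi^{[2]}$ be the quadratic forms for the carriers $0$ and $\pi$. Adding the two Poisson kernels gives
\[
\int\frac{\sin^2(h\xi)\,|\widehat u(\xi)|^2}{\sinh^2(2Nh)+\sin^2(h\xi)}\,\frac{d\xi}{2\pi}=\|u\|_{L^2}^2-\frac{\tanh(2Nh)}{2h}\bigl[\A_0^{[2]}(N)+\A_\pi^{[2]}(N)\bigr].
\]
For $1\ll N\leq h^{-1}$, Lemma~\ref{L:Riccati} with exponent $0$ shows that each form differs from a conserved quantity by $O(N^{-2})$. By \eqref{mass}, the left-hand side thus varies in time by $O(N^{-1})$. Since $e_N$ is bounded, decreases with $N$, and vanishes for $N\geq\frac\pi{2h}$, we conclude that
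\begin{equation}\label{eN}
e_N(t)^2\ls\int\min\{1,d(\xi)/N\}^2\,|\widehat u(0,\xi)|^2\,d\xi+N^{-1}\quad\text{for all }N\geq1.
\end{equation}
For $0<s<\frac12$, summing \eqref{eN} and using the convergence of the data proves \eqref{equi}.

Now let $s\geq\frac12$. Then \eqref{eN} gives $e_N(t)\ls N^{-1/2}$, so $h\sum|u_n|^6\ls1$ by Bernstein's inequality. The equation for $u$ is
\[
i\partial_tu=-h^{-2}(\tau-2+\tau^{-1})u+F(u),\qquad F(u)=\pm|u|^2(\tau u+\tau^{-1}u).
\]
Let $P$ project onto $|\sin h\xi|<\frac34$. After rescaling, the Strichartz estimate \cite[Proposition~4.3]{KOVW} states that on $[-T,T]$,
\[
\|Pu\|_{L^4_t\ell^\infty}\ls\|u(0)\|_{L^2}+\|F(u)\|_{L^1_tL^2}.
\]
The right-hand side is $O(1)$. Also, $\|(1-P)u\|_{\ell^\infty}\ls h^{-1/2}e_{1/(2h)}\ls1$. Hence
\begin{equation}\label{Linfty}
\int_{-T}^T\|u(t)\|_{\ell^\infty}^2\,dt\ls1.
\end{equation}

For $N<\frac\pi{2h}$, let $u_{lo}$ be a smooth Fourier projection of $u$ onto $d\leq N/4$ that is the identity on $d\leq N/8$. Then $\|u_{lo}\|_{\ell^\infty}\ls\|u\|_{\ell^\infty}$. As $d$ is even and subadditive, $F(u_{lo})$ has Fourier support in $d\leq N$. Moreover, $\|F(u)-F(u_{lo})\|_{L^2}\ls\|u\|_{\ell^\infty}^2e_{N/8}$. By the Duhamel formula,
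\[
e_N(t)\leq e_N(0)+C\Bigl|\int_0^t\|u(t')\|_{\ell^\infty}^2\,e_{N/8}(t')\,dt'\Bigr|\quad\text{for all }N\in2^\Z.
\]
The weights $\mu_N=N^s\min\{1,N/K\}$ satisfy $\mu_N\leq8^{s+1}\mu_{N/8}$. Gronwall's inequality and \eqref{Linfty} therefore give
\[
\sum_N\mu_N^2e_N(t)^2\ls\sum_N\mu_N^2e_N(0)^2\ls\int d(\xi)^{2s}\min\{1,d(\xi)/K\}^2|\widehat u(0,\xi)|^2\,d\xi,
\]
uniformly in $K$. As the data converge in $H^s$, this proves \eqref{equi}.
\end{proof}

\section{The Critical Regularity}\label{S:6}

We use the norm inflation theorem of Oh \cite{Oh}. For $s\leq-\frac12$, every ball in $H^s(\R)$, and every $k\geq1$, it provides a solution $q$ of \eqref{NLS} whose initial data is smooth, square-integrable, and in that ball, and which satisfies $\|q(t)\|_{H^s}>k$ for some $0<t<1/k$.

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
Let $\mathcal B_k$ be the set of $\psi_0\in H^s$ for which $\|\psi^h(t)\|_{H^s}\leq k$ whenever $h\leq1/k$ and $t\in[0,1/k]$ lies in the lifespan. For fixed $h$, the map $\psi_0\mapsto\alpha(0)$ is continuous into $\ell^2$, where \eqref{AL} is locally well-posed. So $\mathcal B_k$ is closed. If it contained a ball, then Theorem~\ref{T:main} would give $\|q(t)\|_{H^s}\leq k$ on $[0,1/k]$ for all $L^2$ data in that ball, contradicting Oh's theorem. By Baire's theorem, the complement of $\bigcup_k\mathcal B_k$ is the required set.
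\end{proof}

For the rest of the paper, we take the focusing sign and $\vt=0$. Define frames and spins by
\[
g_n(t)=\Psi_n(t;0)\,g_0(0)\in SU(2)\qtq{and}S_n(t)=g_n(t)^{-1}\sigma_3\,g_n(t),
\]
where $g_0(0)\in SU(2)$ is arbitrary and $\R^3$ is identified with the traceless Hermitian matrices. Changing $g_0(0)$ rotates the spins. They satisfy \eqref{chain} and $|S_{n+1}-S_n|=2|\alpha_n|/\rho_n$. Unlike our other sequences, $g$ and $S$ are regarded as step functions, constant on the cells $[nh,(n+1)h)$.

Since $g_{n+1}=R_ng_n$, the matrix $\Phi_n(t;\lambda)=g_n(t)^{-1}\Psi_n(t;\lambda)g_0(0)$ obeys
\begin{equation}\label{Phi}
\Phi_{n+1}=e^{h\lambda S_n}\Phi_n,\qquad\Phi_n(t;0)=I,\qquad\Phi_0(0;\lambda)=I.
\end{equation}

Our first lemma removes the high frequencies of $u$ from the frame, one dyadic block at a time. Iterated gauge transformations of this kind go back to Tao's work on wave maps \cite{Tao}.

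\begin{lemma}\label{L:gauge}
Let $K\leq h^{-1}$, suppose $\eps:=\|u\|_{-1/2,K}\leq1$, and put $\Omega=\bigl(\begin{smallmatrix}0&u\\-\bar u&0\end{smallmatrix}\bigr)$. There is a locally absolutely continuous $H:\R\to SU(2)$ with
\begin{equation}\label{H}
\|g-H\|_{L^2}\ls K^{-\frac12}\eps\qtq{and}\|H'H^{-1}-P_{\leq K}\Omega\|_{L^1}\ls\eps^2.
\end{equation}
Consequently,
\begin{equation}\label{modulus}
\sup_{|y|\leq1/K}\|g(\cdot+y)-g\|_{L^2}\ls K^{-\frac12}\eps.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $G'=(Q+B'+\E)G$, where $G$ takes values in $SU(2)$ and $Q,B,\E$ in $\mathfrak{su}(2)$. Then $\tilde G=e^{-B}G$ satisfies $\tilde G'=(Q+\tilde\E)\tilde G$, with
\begin{equation}\label{step}
\|\tilde G-G\|_{L^2}\leq\|B\|_{L^2},\qquad\|\tilde\E\|_{L^1}\leq\|\E\|_{L^1}+C\|B\|_{L^2}\bigl(\|Q\|_{L^2}+\|B'\|_{L^2}\bigr).
\end{equation}
This follows from $(e^{-B})'e^B=-\int_0^1e^{-rB}B'e^{rB}\,dr$ and the unitarity of $e^{rB}$.

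Start with the solution $G$ of $G'=h^{-1}(\log R_n)G$ on the $n$th cell that has $G(nh)=g_n$. As $\|\alpha\|_{\ell^2}^2=h\|u\|_{L^2}^2\ls\eps^2$, we have $\|G-g\|_{L^2}\ls h^{1/2}\eps$. Note that $\log R_n=h\Omega(nh)+O(|\alpha_n|^2)$. The step function with values $u_n$ has Fourier transform $\widehat\alpha(h\xi)(1-e^{-ih\xi})/(ih\xi)$. Hence $G'G^{-1}=\Omega+B'+\E$, with
\[
h^{-1}\|B\|_{L^2}+\|B'\|_{L^2}\ls\|u\|_{L^2}\qtq{and}\|\E\|_{L^1}\ls\eps^2.
\]
We apply \eqref{step} with $Q=\Omega$, incurring errors $O(h^{1/2}\eps)$ and $O(\eps^2)$, respectively.

Next apply \eqref{step} for each $N\in\{2K,4K,\ldots\}$ in decreasing order, beginning with the first $N\geq\pi/h$. At each stage, take $Q=P_{\leq N/2}\Omega$ and $B'=(P_{\leq N}-P_{\leq N/2})\Omega$, so that $\|B\|_{L^2}\ls N^{-1}\|P_{\leq N}u\|_{L^2}$. The errors sum to
\[
\sum_NN^{-1}\|P_{\leq N}u\|_{L^2}\ls K^{-\frac12}\eps\qtq{and}\sum_NN^{-1}\|P_{\leq N}u\|_{L^2}^2\ls\eps^2.
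\]
The final matrix $H$ thus satisfies \eqref{H}. Lastly,
\[
\|H(\cdot+y)-H\|_{L^2}\ls|y|\,\|P_{\leq K}u\|_{L^2}+|y|^{\frac12}\eps^2\qtq{and}\|P_{\leq K}u\|_{L^2}\ls K^{\frac12}\eps,
\]
which gives \eqref{modulus}.
\end{proof}

The second lemma expresses the conserved quantity $|a(\kappa)|$ in terms of the spins.

\begin{lemma}\label{L:pursuit}
For each $\kappa>0$ and at each time, there is a $2\kappa$-Lipschitz map $p$ from $\R$ to the unit sphere such that
\begin{equation}\label{spin a}
\log|a(\kappa)|^{-2}=\kappa\|S-p\|_{L^2}^2.
\end{equation}
If $\delta^2:=\kappa\sup_{|y|\leq1/\kappa}\|S(\cdot+y)-S\|_{L^2}^2$ is sufficiently small, then $\log|a(\kappa)|^{-2}\ls\delta^2$.
\end{lemma}

\begin{proof}
By \eqref{Phi}, the vectors $g_n^{-1}v_n$ are the values at $nh$ of a solution to $V'=\kappa(S-I)V$. Let $p=2VV^*/|V|^2-I$, viewed as a unit vector in $\R^3$. Then
\[
(\log|V|^2)'=-\kappa|S-p|^2\qtq{and}p'=2\kappa S^\perp,\qtq{where}S^\perp=S-(S\cdot p)p.
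\]
Integrating the first identity and using Lemma~\ref{L:Jost}(c) gives \eqref{spin a}.

Let $\bar S(x)$ be the average of $S$ over $[x-\kappa^{-1},x]$, and put
\[
f=|p-\bar S|^2\qtq{and}\eta=|S-\bar S|^2+\kappa^{-2}|\bar S'|^2.
\]
Then $\kappa\int\eta\leq2\delta^2$. As $x\to-\infty$, we have $f(x)\to0$, because $v_n\to(1,0)^T$ and $\alpha_n\to0$. Differentiating,
\[
f'=-4\kappa\bar S\cdot S^\perp-2(p-\bar S)\cdot\bar S'\leq-2\kappa|S^\perp|^2+2\kappa\eta+2\kappa\sqrt{f\eta}.
\]

We claim that $f\ls|S^\perp|^2+\eta$ wherever $f\leq1$. This is clear if $|S-\bar S|\geq\frac12$. Otherwise $|S-p|\leq\frac32$, so $|S+p|\geq1$ and $|S-p|\leq|S-p||S+p|=2|S^\perp|$, which again gives the claim. Thus
\[
f'\leq-c\kappa f+C\kappa\eta\quad\text{wherever }f\leq1.
\]
For small $\delta$, a continuity argument from $-\infty$ shows that $f\ls\delta^2$ everywhere. Integrating then gives $\kappa\int f\ls\delta^2$, and so $\kappa\|S-p\|_{L^2}^2\ls\delta^2$.
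\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:spin}]
As in \eqref{other}, $u(0)\to\psi_0$ in $H^{-1/2}$. Hence
\begin{equation}\label{tail}
\lim_{K\to\infty}\limsup_{h\to0}\|u(0)\|_{-1/2,K}=0.
\end{equation}

\emph{The initial frames.} By \eqref{modulus} and \eqref{tail}, the frames $g^h(0)$ are precompact in $L^2_{loc}$ along any sequence $h\to0$. By \eqref{H} and unitarity, $H$ is uniformly within $O(\eps^2)$ of an $SU(2)$-valued solution of $G'=(P_{\leq K}\Omega)G$. For fixed $K$, the coefficient of this equation converges in $L^2$ to a limit determined by $\psi_0$. Sending $h\to0$ and then $K\to\infty$, we see that any two subsequential limits of $g^h(0)$ differ by a constant right factor in $SU(2)$. This holds even if they come from different families with the same $\psi_0$. We may therefore choose the rotations so that $S^h(0)\to S_{in}$ in $L^2_{loc}$, where $S_{in}$ is a fixed function determined by $\psi_0$.

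\emph{Compactness.} By \eqref{modulus}, \eqref{tail}, and Lemma~\ref{L:pursuit},
\begin{equation}\label{a to 1}
\lim_{\kappa\to\infty}\liminf_{h\to0}|a^h(\kappa)|=1.
\end{equation}
Since $a$ is conserved, \eqref{spin a} shows that for large $\kappa$ and small $h$, each $S^h(t)$ lies within $O(\kappa^{-1/2})$ in $L^2$ of a $2\kappa$-Lipschitz map into the sphere. So if $h_j\to0$ and $t_j\to t$, then $S^{h_j}(t_j)$ is precompact in $L^2_{loc}$.

\emph{Uniqueness.} Consider two such sequences, possibly from different families, with the same $t$ and $S_{in}$. Suppose that they converge to $S$ and $S_*$. Both are admissible by \eqref{a to 1}. Fix $x$ and apply Proposition~\ref{P:rigid} at the sites $\lfloor x/h_j\rfloor$, with $\Phi_n$ and $g_n^{-1}X_n$ in place of $\Psi_n$ and $X_n$.

We must check that $Y^{-1}Y_*$ is diagonal for large $\kappa$. Let $Z$ solve $Z'=\kappa S_{in}Z$ with $Z(0)=I$. By \eqref{Phi} and Gronwall's inequality, $\Phi_{\lfloor y/h_j\rfloor}(0;\kappa)\to Z(y)$ for every $y$. By \eqref{factor} and Lemma~\ref{L:Jost}(b), the matrices $Z(y)Ye^{-\kappa y\sigma_3}$ and $Z(y)Y_*e^{-\kappa y\sigma_3}$ are bounded in $y$, as are their inverses. Hence $e^{\kappa y\sigma_3}Y^{-1}Y_*e^{-\kappa y\sigma_3}$ is bounded on $\R$, which forces $Y^{-1}Y_*$ to be diagonal.

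Thus $E$ is constant, and $E(0)=I$ by \eqref{Phi}. So the two limiting transfer matrices coincide, and hence so do their $\lambda$-derivatives. Differentiating \eqref{Phi} at $\lambda=0$, as in Sym's formula \cite{Sym}, gives
\[
\partial_\lambda\Phi_n(t;0)-\partial_\lambda\Phi_{n'}(t;0)=h\sum_{n'\leq k<n}S_k(t).
\]
Applying the above at two points $x'<x$, we find $\int_{x'}^xS=\int_{x'}^xS_*$. Therefore $S=S_*$.

We have shown that $S^{h_j}(t_j)$ converges in $L^2_{loc}$ whenever $h_j\to0$ and $t_j\to t$, and that the limit depends only on $t$ and $S_{in}$. It follows that the limit is continuous in $t$ and that the convergence is locally uniform in time.
\end{proof}

\end{document}
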